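\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On Quermassintegral Inequalities without Star-shapedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Alexandrov--Fenchel inequalities for outward minimizing $k$-convex domains, for every order $k$ and in every dimension. No star-shapedness, symmetry or topological condition is imposed. This extends a theorem of Huisken from the mean curvature to all higher order mean curvatures. As a consequence we solve the symmetrization problem for Hessian operators on convex and on star-shaped domains: the P\'olya--Szeg\H{o}, Talenti and Faber--Krahn inequalities hold without convexity of the level sets. In the proof, the inverse curvature flow is replaced by the slices of one smooth closed hypersurface in one more dimension. The slices may change their topology, but they satisfy a reflection comparison, in the spirit of the $\rho$-reflection property of \cite{FK,KK}, which forces them to become round.
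\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the family of inequalities
\begin{equation}\label{AF}
R_k(\Omega)\geq R_j(\Omega),\qquad 0\leq j<k\leq n-2,
\end{equation}
for bounded open sets $\Omega\subset\R^n$ with smooth boundary, not necessarily connected. Here
\[
I_j(\Omega):=\frac1{c_j}\int_{\partial\Omega}\sigma_j(\kappa),\qquad c_j:=\binom{n-1}{j}|\Sp^{n-1}|,\qquad R_j(\Omega):=I_j(\Omega)^{\frac1{n-1-j}},
\]
and $\sigma_j(\kappa)$ is the $j$-th elementary symmetric function of the principal curvatures. For a ball, each $R_j$ is the radius. Let $\Gamma_k:=\{\sigma_1>0,\dots,\sigma_k>0\}$. We call $\Omega$ \emph{$k$-convex} if $\kappa\in\overline{\Gamma}_k$ on $\partial\Omega$, and \emph{strictly $k$-convex} if $\kappa\in\Gamma_k$.

\medskip

For convex sets \eqref{AF} is a case of the Alexandrov--Fenchel inequalities \cite{Sch}, and it is conjectured to hold for all $k$-convex sets. A natural tool is the expanding flow with normal velocity
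\begin{equation}\label{flow}
V=b\,\frac{\sigma_k}{\sigma_{k+1}},\qquad b:=\frac{n-k-1}{k+1}.
\end{equation}
Along this flow $R_k$ grows exactly like $e^{\tau}$ in the time $\tau$, while $R_j$ grows at least that fast. So \eqref{AF} follows once the flow is known to become round. This is the case for star-shaped data. Other data can develop singularities. For the inverse mean curvature flow they are handled by the weak theory of \cite{HI}, but we know of no counterpart of that theory for the fully nonlinear flow \eqref{flow}.

\medskip

We start from the idea, used by Kim and Kwon \cite{KK} for mean curvature flow with forcing, that geometric control can be obtained by comparing a solution with its own mirror images. If this comparison holds for all hyperplanes that miss a ball $B_\rho$, then the boundary lies in an annulus whose width is a fixed multiple of $\rho$. In \cite{KK} this keeps a nearly round set nearly round. For an expanding flow no smallness is needed, since the set grows while $\rho$ stays fixed. The comparison also does not see the topology of the set.

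\medskip

To use this idea through singularities, we solve an elliptic equation for a long and thin closed hypersurface $M\subset\R^{n+1}$. The set $\Omega$ enters only through a source term near the far end of $M$. After rescaling, the horizontal slices of $M$ play the role of the flow \eqref{flow}. They can merge and change topology while $M$ stays smooth.

\medskip

Before stating the results we introduce two classes of sets.

\begin{DEF}\label{def-om}
Let $I_j^*(\Omega)$ be the infimum of $I_j(D)$ over all bounded, smooth, strictly $(j+1)$-convex open sets $D\supset\overline\Omega$. We say that $\Omega$ is \emph{outward minimizing of order $j$} if $I_j^*(\Omega)\geq I_j(\Omega)$.
\end{DEF}

Sets that are outward minimizing in the usual sense are outward minimizing of order $0$.

\begin{DEF}\label{def-ex}
$\Omega$ is \emph{$m$-exhaustible} if $\Omega=\{w<0\}$ for some $w\in C^\infty(\R^n)$ such that $D^2w\in\Gamma_m$ everywhere, $w\to\infty$ at infinity, and $Dw\neq0$ on $\partial\Omega$.
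\end{DEF}

Every convex or star-shaped set that is strictly $(m-1)$-convex is $m$-exhaustible (Lemma~\ref{examples}). Here star-shaped means that $(x-x_0)\cdot\nu>0$ on $\partial\Omega$ for some $x_0$. The class is much larger. For $x=(x',x'')\in\R^{d+1}\times\R^{n-d-1}$ with $d\leq n-m-1$ and $K$ large, it contains $\{(|x'|^2-1)^2+K|x''|^2<\frac12\}$, which is diffeomorphic to $\Sp^d\times B^{n-d}$.

\medskip

Our first result gives the substitute for the flow. The time corresponds to $-\log t$.

\begin{THM}{\rm[Geometric properties, Theorem~\ref{geometry}]}\label{T1}
Let $\Omega\subset\subset B_\rho(0)$. The rescaled slices $D_t$ of the hypersurface constructed in section~\ref{sec_app} contain $\overline\Omega$ and grow as $t$ decreases from $1$. For a.e.\ $t$ they are smooth and strictly $k$-convex. For $t\geq t_0$, where $t_0>0$ can be taken arbitrarily small, they satisfy
\[
\sup_{y\in\partial D_t}|y|-\inf_{y\in\partial D_t}|y|\leq3\rho .
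\]
\end{THM}

Combined with integral identities on $M$, this yields our main inequality. We write $I_k^+(\Omega):=c_k^{-1}\int_{\partial\Omega\cap\{\kappa\in\Gamma_k\}}\sigma_k$, which equals $I_k(\Omega)$ when $\Omega$ is $k$-convex.

\begin{THM}{\rm[Quermassintegral inequalities, Theorems~\ref{main} and \ref{equality}]}\label{T2}
Let $0\leq j<k\leq n-2$. Every bounded open set $\Omega\subset\R^n$ with smooth boundary satisfies
\begin{equation}\label{hull}
I_k^+(\Omega)^{\frac1{n-1-k}}\geq I_j^*(\Omega)^{\frac1{n-1-j}}.
\end{equation}
In particular \eqref{AF} holds if $\Omega$ is $k$-convex and outward minimizing of order $j$. All $(k+1)$-exhaustible sets have these properties, and among them only balls give equality in \eqref{AF}.
\end{THM}

Our main application concerns the Hessian operator $\sigma_m(D^2u)$. The level sets of admissible functions are $(m-1)$-convex, but in general they are neither convex nor star-shaped, even if the domain is convex. Symmetrization for this operator requires the top inequality $R_{m-1}\geq R_{m-2}$ for these level sets. Theorem~\ref{T2} provides it.

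\begin{THM}{\rm[Symmetrization, Theorem~\ref{symm}]}\label{T3}
Let $2\leq m\leq n-1$ and let $\Omega$ be $m$-exhaustible. Then the P\'olya--Szeg\H{o} and Talenti inequalities for $\sigma_m(D^2u)$ hold for admissible functions on $\Omega$, with no condition on their level sets. If $\Omega$ is connected, its $m$-Hessian eigenvalue satisfies
\[
\lambda_m(\Omega)\geq\lambda_m(B_R),\qquad R=R_{m-2}(\Omega),
\]
with equality only if $\Omega$ is a ball.
\end{THM}

We do not prove \eqref{AF} for all $k$-convex sets. The quantity $I_j^*(\Omega)$ can be smaller than $I_j(\Omega)$, for instance for two convex bodies separated by a thin gap, and then \eqref{hull} is weaker than the conjecture.

\bigskip

{\bf Literature}

\medskip

Trudinger \cite{Tr1} proposed to prove \eqref{AF} by solving curvature equations with obstacles. His argument is regarded as incomplete, see \cite{GL,CW1}. Guan and Li \cite{GL} proved \eqref{AF} for star-shaped $k$-convex sets, using the flows of Gerhardt \cite{Ge} and Urbas \cite{Ur}. For $k=1$, Huisken replaced star-shapedness by the outward minimizing property (see \cite{GL,FS}). Agostiniani, Fogagnolo and Mazzieri \cite{AFM} then bounded the area of the minimizing hull by $\int|H|$. These are the closest precedents of Theorem~\ref{T2}, which is new for $k\geq2$. Under the stronger assumption of $(k+1)$-convexity, optimal transport gives \eqref{AF} with a non-sharp constant \cite{CW1}, as well as sharp bounds for the volume \cite{CW2,Qiu}.

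\medskip

There has been much recent progress. In $\R^3$ the conjecture has been proved by Li and Li \cite{LL2} and by Fogagnolo and Mazzieri \cite{FM}; see also the related work of Topping \cite{To}. For $k\geq2$, the sharp results known to us beyond \cite{GL} need a special structure: spiral-star-shaped sets \cite{Li}, a class of axisymmetric hypersurfaces \cite{SW}, or $k=n-2$ with $\partial\Omega$ diffeomorphic to a sphere \cite{LL1}.

\medskip

Symmetrization by quermassintegrals was developed by Tso \cite{Tso} for functions with convex level sets. Trudinger's extension to admissible functions \cite{Tr2} relies on \cite{Tr1}, and later work such as \cite{DG} again assumes convex level sets. This convexity is a difficult property for solutions of Hessian equations; see \cite{MX,LMX,Sa} for $m=2$, $n=3$. For $m=2$ the geometric input of Theorem~\ref{T3} is Huisken's inequality. For $3\leq m\leq n-1$ the theorem is, to our knowledge, new even for convex $\Omega$.

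\medskip

Several of our tools have earlier sources. Alexandrov reflection for expanding flows goes back to Chow and Gulliver \cite{CG}; see \cite{BEM} for level set flows in hyperbolic space. The $\rho$-reflection property was introduced by Feldman and Kim \cite{FK}. Adding a dimension to smooth a flow is the idea behind elliptic regularization \cite{HI}. The use of an obstacle follows \cite{Tr1}. Our equation is of the type studied in \cite{GZ}, and it is related to the prescription of curvature measures \cite{GLL}.

\bigskip

{\bf Outline of the paper}

\medskip

In section~\ref{sec_app} we introduce the equation for $M$, choose its source and construct barriers. Section~\ref{sec_geo} contains the reflection comparison and the proof of Theorem~\ref{T1}. In section~\ref{sec_int} we show that, as $M$ becomes long, the curvature integrals of its slices obey the growth laws of \eqref{flow}. These two parts are combined in section~\ref{sec_con} to prove \eqref{hull}. Section~\ref{sec_exh} treats exhaustible sets and the equality case, and section~\ref{sec_sym} proves Theorem~\ref{T3}. The a priori estimates and an algebraic inequality are given in the appendices.

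\section{The Approximating Problem}\label{sec_app}

Throughout, $1\leq k\leq n-2$, $m:=k+1$ and $b:=(n-m)/m$. We first collect notation and standard facts; see \cite{HS,Re,Wa2}.

\medskip

\noindent$\bullet$ For a symmetric $n\times n$ matrix $A$, we apply $\sigma_j$ and $\Gamma_j$ to its eigenvalues. The Newton tensors $T_j:=\partial\sigma_{j+1}/\partial A$ satisfy
\[
\tr T_j=(n-j)\sigma_j,\qquad T_jA=\sigma_{j+1}\mathrm{Id}-T_{j+1},\qquad \tr(T_jA)=(j+1)\sigma_{j+1}.
\]

\noindent$\bullet$ If $\xi$ is a unit vector and $A_\xi$ is the restriction of $A$ to $\xi^\perp$, then $\sigma_j(A_\xi)=T_j(\xi,\xi)$. If $A\in\Gamma_i$, then $A_\xi\in\Gamma_{i-1}$, and so $T_j>0$ for $j<i$.

\noindent$\bullet$ $\Gamma_i$ is a convex cone, stable under addition of nonnegative matrices, and $\sigma_i=0$ on $\partial\Gamma_i$. The functions $\sigma_i^{1/i}$ and $\sigma_i/\sigma_{i-1}$ are nondecreasing and concave on $\Gamma_i$.

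\noindent$\bullet$ Let $E_j$ be $\sigma_j$ normalized by $E_j(1,\dots,1)=1$. Newton's inequality $E_{j-1}E_{j+1}\leq E_j^2$ holds for all real vectors. On $\Gamma_i$ the quotients $E_j/E_{j-1}$, $1\leq j\leq i$, are strictly decreasing in $j$, unless all entries are equal.

\noindent$\bullet$ Points of $\R^{n+1}$ are written $X=(x,z)=r\omega$, with $x\in\R^n$, $r=|X|$ and $\omega\in\Sp^n$. For a hypersurface with outer normal $\nu$ and second fundamental form $A$, we set $s:=X\cdot\nu$.

\subsection{The equation}

Given a positive function $G\in C^\infty(\Sp^n)$, we look for a closed radial graph $M=\{\varrho(\omega)\omega:\omega\in\Sp^n\}$ with $A\in\Gamma_m$ and
\begin{equation}\label{eq}
Q[M]:=\sigma_m(A)-\frac bs\,\sigma_k(A)=g(X),\qquad g(X):=G(\omega)\,r^{-n-1}.
\end{equation}
We denote by $\B$ the open region enclosed by $M$. The constant $b$ is such that $Q=0$ on the cylinders $\{|x|=\text{const}\}$. The power of $r$ is such that $g\,s\,dA=G\,d\omega$. With $\gamma:=g^{1/m}$, equation \eqref{eq} reads
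\begin{equation}\label{eqF}
F(A,\gamma):=\frac{\sigma_m(A)-\gamma^m}{\sigma_k(A)}=\frac bs,
\end{equation}
and $F$ is strictly increasing in $A\in\Gamma_m$. The following theorem is proved in Appendix~\ref{app_reg}.

\begin{thm}\label{exist}
For every positive $G\in C^\infty(\Sp^n)$, \eqref{eq} has a smooth solution with $A\in\Gamma_m$.
\end{thm}

\begin{lem}\label{touch}
Let $M$ solve \eqref{eq}, and let $S$ be a piece of smooth hypersurface that is tangent to $\mu M$ at $X$, with the same normal.
\begin{itemize}
\item[(a)] If $\mu>1$ and $S$ touches $\mu M$ from inside, then $A_S\in\Gamma_m$ and $Q[S]>g$ at $X$.
\item[(b)] If $\mu<1$, $S$ touches $\mu M$ from outside and $A_S\in\Gamma_m$, then $Q[S]<g$ at $X$.
\end{itemize}
\end{lem}

\begin{proof}
By scaling, $\mu M$ solves \eqref{eqF} with $\gamma^m=\mu^{n+1-m}g$. In case (a) we have $A_S\geq A_{\mu M}$ at $X$. Hence $A_S\in\Gamma_m$ and $F(A_S,\gamma)\geq b/s$, that is, $Q[S]\geq\mu^{n+1-m}g>g$. Case (b) is the same with the inequalities reversed.
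\end{proof}

\subsection{The source and the barriers}

Fix a bounded smooth open set $\Omega\subset\subset B_\rho(0)$ and a small $\e>0$. The height $\ell$ will be large, and we send $\ell\to\infty$ before $\e\to0$. Constants $C$ may depend on $\e$ but never on $\ell$. Constants $C_0$ depend only on $\Omega$.

Our obstacle is the closed $\e$-neighborhood $N$ of $\overline\Omega\times\{\ell\}$ in $\R^{n+1}$. For large $\ell$ it lies in the open cone $\mathcal C:=\{|x|<\rho z/\ell\}$. Its boundary is $C^{1,1}$. It consists of the two flat faces $\Omega\times\{\ell\pm\e\}$ and of the rim
\[
\mathcal R:=\{(p+\e\cos\theta\,\nu_\Omega(p),\ \ell+\e\sin\theta):\ p\in\partial\Omega,\ |\theta|\leq\pi/2\}.
\]
Let $\mathcal R^+$ be the compact subset of $\mathcal R$ on which $s\geq0$ and $A\in\overline\Gamma_m$. Define
\[
G^*(\omega):=\max\{r^{n+1}\sigma_m(A):\ r\omega\in\mathcal R^+\},
\]
with $G^*(\omega)=0$ if the ray misses $\mathcal R^+$. This function is upper semicontinuous and at most $C\ell^{n+1}$, and it has compact support in $\mathcal C\cap\Sp^n$.

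\begin{lem}\label{mass}
$\displaystyle m\int_{\Sp^n}G^*\,d\omega\leq\ell\,c_k\big(I_k^+(\Omega)+C_0\e\big)+C$.
\end{lem}

\begin{proof}
The principal curvatures of $\mathcal R$ are $1/\e$ and $\tilde\kappa_i\cos\theta$, where $\tilde\kappa_i=\kappa_i(p)/(1+\e\kappa_i(p)\cos\theta)$. Its area element is $\e\prod_i(1+\e\kappa_i\cos\theta)\,d\theta\,dp$. Hence
\[
\sigma_m\,dA=\big(\cos^k\theta\,\sigma_k(\kappa(p))+O(\e)\big)\,d\theta\,dp,\qquad s=\ell\sin\theta+O(1).
\]
At points of $\mathcal R^+$ with $\cos\theta>0$ we have $\tilde\kappa\in\overline\Gamma_k$. So either $\kappa(p)\in\Gamma_k$, or $\kappa(p)$ is within $C_0\e$ of $\partial\Gamma_k$, in which case $|\sigma_k(\kappa(p))|\leq C_0\e$. The radial projection has Jacobian $|s|r^{-n-1}$, and thus $\int G^*d\omega\leq\int_{\mathcal R^+}\sigma_m\,s\,dA$. We conclude from $\int_0^{\pi/2}\cos^k\theta\sin\theta\,d\theta=1/m$.
\end{proof}

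Choose $G_1\in C_c^\infty(\mathcal C\cap\Sp^n)$ with $G^*\leq G_1\leq C\ell^{n+1}$ and $\int(G_1-G^*)\,d\omega\leq1$. From now on $M$ is a solution of \eqref{eq} with
\[
G:=G_1+G_0,
\]
where the constant $G_0\in(0,1]$ is fixed in the next proof.

\begin{prop}\label{barrier}
There are constants $a$ and $\Lambda$, independent of $\ell$, such that for large $\ell$ and sufficiently small $G_0$,
\[
N\subset\overline\B\subset\{|x|\leq a,\ |z|\leq\Lambda\ell\}.
\]
Moreover $\int_{M\cap\{z<\ell-\e\}}G\,d\omega\leq C$.
\end{prop}

\begin{proof}
1. Suppose that $N\not\subset\overline\B$. Then $\partial N$ touches $\mu M$ from inside at some point $X$, for some $\mu>1$. Since $s>0$ at $X$, this point is not on the closed lower face.

Suppose that $X$ is on the closed upper face. Near $X$, the hypersurface $\mu M$ is the graph of a function whose gradient vanishes at the touching point and whose minimum over $\overline\Omega$ is attained there. The Hessian of this function is then nonnegative on a half-space of directions, and hence on all directions. So $A_{\mu M}\leq0$, which contradicts $\sigma_1>0$.

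Thus $X$ is an interior point of $\mathcal R$. By Lemma~\ref{touch}(a), $X\in\mathcal R^+$ and $\sigma_m\geq Q[\mathcal R]>G^*r^{-n-1}$ at $X$. This contradicts the definition of $G^*$.

\medskip

2. Let $a:=4\rho\Lambda$, $c:=\Lambda\ell$ and $\ell\geq16\rho$, and let $\mathcal E$ be the ellipsoid $|x|^2/a^2+z^2/c^2=1$. On $\mathcal E$ we have $s^{-2}=|x|^2/a^4+z^2/c^4$, so $s\geq a$. The principal curvatures are $\kappa:=s/a^2$, with multiplicity $n-1$, and $\kappa_n:=s^3/(a^2c^2)$. Since $b\binom{n-1}k=\binom{n-1}m$,
\[
s\,Q[\mathcal E]=\tbinom{n-1}m\kappa^k(s\kappa-1)+\kappa^{k-1}\kappa_n\Big[\tbinom{n-1}ks\kappa-b\tbinom{n-1}{k-1}\Big].
\]
Here $s\kappa=s^2/a^2\geq1$ and $b\binom{n-1}{k-1}<\binom{n-1}k$. It follows that
\[
Q[\mathcal E]>\kappa^m(1-a^2/s^2)\geq0 .
\]
On $\mathcal E\cap\mathcal C$ we have $|x|\leq a/4$, so that $r\geq c/2$ and $s\geq2a$. There
\[
Q[\mathcal E]\geq(4\rho\Lambda)^{-m},\qquad g\leq C\Lambda^{-n-1},
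\]
with $C$ independent of $\Lambda$. Since $m<n+1$, we can fix $\Lambda$ so that $Q[\mathcal E]\geq g$ on $\mathcal E\cap\mathcal C$. Outside $\mathcal C$ we have $g=G_0r^{-n-1}$, and we choose $G_0=G_0(\ell)$ so small that $Q[\mathcal E]\geq g$ there too. If $\overline\B$ were not enclosed by $\mathcal E$, then $\mathcal E$ would touch $\mu M$ from outside for some $\mu<1$. This contradicts Lemma~\ref{touch}(b).

\medskip

3. If $G^*(\omega)>0$, then the ray through $\omega$ meets $N\subset\overline\B$, so it meets $M$ at height at least $\ell-\e$. Hence the last integral in the statement is at most $\int(G-G^*)\,d\omega\leq1+|\Sp^n|$.
\end{proof}

\section{Geometry of the Slices}\label{sec_geo}

In this section we show that the slices of $M$ are nearly round far from the obstacle. For $t>0$ let
\[
D_t:=\{y\in\R^n:\ t\,(y,\ell)\in\B\},
\]
so that the slice of $\B$ at height $t\ell$ is $tD_t$. The only tool is the following comparison of $M$ with its mirror images.

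\begin{thm}\label{reflection}
{\rm(Reflection Comparison)} Let $\xi\in\Sp^n$ be such that $\mathcal C\subset\{X\cdot\xi\leq0\}$, and let $\Psi$ be the reflection across $\xi^\perp$. Then
\[
\varrho(\omega)\leq\varrho(\Psi\omega)\quad\hbox{ whenever }\omega\cdot\xi\geq0 .
\]
\end{thm}

\begin{proof}
Otherwise the maximum $\mu$ of $\varrho/(\varrho\circ\Psi)$ on the closed hemisphere $\{\omega\cdot\xi\geq0\}$ is larger than $1$. It is attained at some $\omega$ with $\omega\cdot\xi>0$. Then $M$ touches $\mu\Psi(M)$ from inside at $\varrho(\omega)\omega$. The hypersurface $\Psi(M)$ solves \eqref{eq} with source $G\circ\Psi$, so Lemma~\ref{touch}(a) gives $G(\omega)>G(\Psi\omega)$. This is impossible, because $G(\omega)=G_0=\min G$.
\end{proof}

\begin{thm}\label{geometry}
The sets $D_t$ are nonincreasing in $t$ and satisfy $\overline\Omega\subset D_t\subset\overline B_{a/t}$ for $t\leq1$. For a.e.\ $t\in(0,1)$ they are smooth and strictly $k$-convex. If $2a/\ell\leq t\leq1$, then
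\begin{equation}\label{annulus}
y\in D_t\ \hbox{ and }\ |y'|\leq|y|-3\rho\quad\Longrightarrow\quad y'\in D_t .
\end{equation}
\end{thm}

\begin{proof}
The first statement follows from Proposition~\ref{barrier} and the fact that $M$ is a radial graph.

Let $e$ be the vertical unit vector, $e^\top$ its tangential part, and $\psi:=|e^\top|$. By Sard's theorem, for a.e.\ $z$ we have $\psi>0$ on the slice $\Sigma_z$ of $M$ at height $z$. Then $\Sigma_z$ is smooth. Its second fundamental form in $\R^n$ is $\psi^{-1}A$, restricted to the orthogonal complement of $e^\top$. This restriction belongs to $\Gamma_k$.

To prove \eqref{annulus}, let $\omega$ and $\omega'$ be the directions of $(y,\ell)$ and $(y',\ell)$. Their angles with $e$ are $\vartheta=\arctan(|y|/\ell)$ and $\vartheta'=\arctan(|y'|/\ell)$. Since $|y|\leq a/t\leq\ell/2$, we have $\vartheta-\vartheta'\geq2\rho/\ell$. On the other hand $\mathcal C\cap\Sp^n$ is a cap centered at $e$ of radius at most $\rho/\ell$. By the triangle inequality, every point of this cap is at least as close to $\omega'$ as to $\omega$. So Theorem~\ref{reflection} applies with $\xi=(\omega-\omega')/|\omega-\omega'|$, and it gives $\varrho(\omega')\geq\varrho(\omega)$. Therefore
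\[
\varrho(\omega')\cos\vartheta'\geq\varrho(\omega)\cos\vartheta>t\ell,
\]
which means that $y'\in D_t$.
\end{proof}

\section{Curvature Integrals of the Slices}\label{sec_int}

In this section we identify the limits of the curvature integrals of the slices as $\ell\to\infty$. We write $t=z/\ell$, $\nu_z:=\nu\cdot e$ and $\tau_j:=T_j(e^\top,e^\top)$. Note that $\psi^2=1-\nu_z^2$ and $0\leq\tau_j\leq(n-j)\sigma_j$ for $j\leq k$. Unless stated otherwise, integrals are taken over $M$, and $\zeta=\zeta(t)$ is a smooth function.

\subsection{Integral identities}

The Newton tensors of $M$ are divergence free \cite{Re}. Hence every Lipschitz vector field $Y:M\to\R^{n+1}$ satisfies
\begin{equation}\label{div}
\int\sum_{p,q}T_j^{pq}\,D_{e_p}Y\cdot e_q=(j+1)\int\sigma_{j+1}\,Y\cdot\nu,
\end{equation}
where $e_p$ is an orthonormal tangent frame. We take $Y=\zeta X$ and $Y=\zeta\,(x,0)$, and then $Y=\zeta\nu_ze$ with index $j-1$. Using $\nabla\nu_z=Ae^\top$ we obtain, for $0\leq j\leq k$,
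\begin{align}
\int\zeta\,(n-j)\sigma_j+\ell^{-1}\zeta'\,T_j(e^\top,X^\top)&=(j+1)\int\zeta\,s\,\sigma_{j+1},\label{id1}\\
\int\zeta\big((n-j)\sigma_j-\tau_j\big)+\ell^{-1}\zeta'\,T_j(e^\top,x^\top)&=(j+1)\int\zeta\,(x\cdot\nu)\,\sigma_{j+1},\label{id2}\\
\int\zeta\,(\sigma_j-\tau_j)+\ell^{-1}\zeta'\nu_z\tau_{j-1}&=(j+1)\int\zeta\,\nu_z^2\,\sigma_j.\label{id3}
\end{align}
For $j=0$ the last identity holds pointwise, with $\tau_{-1}:=0$. For $j=k$, inserting \eqref{eq} into \eqref{id1} and using $n-k-mb=1$ gives
\begin{equation}\label{id4}
\int\zeta\sigma_k+\ell^{-1}\zeta'\,T_k(e^\top,X^\top)=m\int\zeta\,G\,d\omega .
\end{equation}

\begin{lem}\label{bounds}
We have $\int\sigma_k\leq\ell\,c_k(I_k^+(\Omega)+C_0\e)+C$. For $0\leq j\leq k$ and $t_0>0$,
\[
\int\sigma_j\leq C\ell,\qquad \int_{\{t\geq t_0\}}|\nu_z|\,\sigma_j\leq C/t_0 .
\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{id4} with $\zeta=1$ and Lemma~\ref{mass}. With $\zeta=1$, \eqref{id3} gives $\int\tau_j\leq\int\sigma_j$. Then \eqref{id2} gives $(n-1-j)\int\sigma_j\leq(j+1)a\int\sigma_{j+1}$ for $j<k$, and the second bound follows by downward induction.

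Next, $\int s\,\sigma_j\leq C\ell$. For $j\geq1$ this follows from \eqref{id1}, and for $j=0$ from $\int s=(n+1)|\B|$. Since $|z\nu_z|\leq s+a$, we obtain the third bound.
\end{proof}

By Lemma~\ref{bounds}, there are a sequence $\ell\to\infty$ and finite measures $\mu_0,\dots,\mu_k$ on $(0,\infty)$ such that
\begin{equation}\label{limit}
\mu_j(\zeta)=\lim\frac1{c_j\ell}\int\zeta\,\sigma_j=\lim\frac1{c_j\ell}\int\zeta\,\tau_j\qquad\hbox{for all }\zeta\in C_c^\infty(0,\infty).
\end{equation}
The two limits agree by \eqref{id3} and the third bound in Lemma~\ref{bounds}. We also record that on $\{t\geq t_0\}$, since $X^\top=ze^\top+x^\top$ and $|x|\leq a$,
\begin{equation}\label{vertical}
\ell^{-1}T_j(e^\top,X^\top)=t\,\tau_j+O(\sigma_j/\ell),\qquad r^{-2}T_j(X^\top,X^\top)=\tau_j+O(\sigma_j/\ell).
\end{equation}

\subsection{Growth laws}

The next two propositions correspond to the two properties of \eqref{flow} mentioned in the introduction.

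\begin{prop}\label{conserve}
On $(0,1)$ we have $\mu_k=\beta\,dt$, for a constant $\beta\leq I_k^+(\Omega)+C_0\e$.
\end{prop}

\begin{proof}
For $\zeta\in C_c^\infty(0,1)$, the right side of \eqref{id4} is bounded, by Proposition~\ref{barrier}. Dividing by $\ell$ and using \eqref{limit} and \eqref{vertical}, we find $\mu_k\big((t\zeta)'\big)=0$. So $\mu_k$ has a constant density $\beta$ on $(0,1)$. This constant is at most the total mass of $\mu_k$, which is bounded by Lemma~\ref{bounds}.
\end{proof}

\begin{prop}\label{monotone}
For $0\leq j<k$ we have $\mu_j=p_j(t)\,dt$ with $p_j$ nonincreasing.
\end{prop}

\begin{proof}
Let $q:=s/r\in(0,1]$. Where $q<1$, set $\xi:=X^\top/|X^\top|$ and $\theta_i:=T_i(\xi,\xi)$. By \eqref{eq} we have $\sigma_m/\sigma_k\geq b/s$. Hence Lemma~\ref{newton} provides a constant $\alpha=\alpha(n,k,j)$ with
\begin{equation}\label{pointwise}
s\big[(j+1)\sigma_{j+1}+\alpha(\sigma_{j+1}-\theta_{j+1})\big]\geq(n-1-j)\,\theta_j .
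\end{equation}
We produce the left side from \eqref{div} by taking
\[
Y=\zeta\,\varphi(q)X,\qquad \varphi(q):=\big(1-\min\{q,\tfrac12\}^2\big)^{\alpha/2},\qquad 0\leq\zeta\in C_c^\infty(0,\infty).
\]
Since $\nabla q=AX^\top/r-sX^\top/r^3$ and $|X^\top|^2=r^2(1-q^2)$,
\[
T_j(\nabla q,X^\top)=(1-q^2)\big[r(\sigma_{j+1}-\theta_{j+1})-q\,\theta_j\big].
\]
On $U:=\{q<\frac12\}$ we have $(1-q^2)\varphi'=-\alpha q\varphi$, and $\nabla\varphi=0$ a.e.\ outside $U$. Thus \eqref{div} becomes
\begin{align*}
\int\varphi\big[\zeta(n-j)\sigma_j+\ell^{-1}\zeta'\,T_j(e^\top,X^\top)\big]+\alpha\int_U\zeta\varphi\,q^2\theta_j
&=\int\zeta\varphi\,s\big[(j+1)\sigma_{j+1}+\alpha\chi_U(\sigma_{j+1}-\theta_{j+1})\big]\\
&\geq(n-1-j)\int_U\zeta\varphi\,\theta_j .
\end{align*}
In the last step we used \eqref{pointwise} on $U$, and $\sigma_{j+1}>0$ outside $U$.

On the support of $\zeta$ we have $q\leq|\nu_z|+a/z$, so the integral of $q\sigma_j$ over this support is bounded by Lemma~\ref{bounds}. Moreover $|\varphi-1|+(1-\chi_U)\leq Cq$, and by \eqref{vertical} we have $(1-q^2)\theta_j=\tau_j+O(\sigma_j/\ell)$. Dividing by $c_j\ell$ and passing to the limit, we obtain
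\[
(n-j)\,\mu_j(\zeta)+\mu_j(t\zeta')\geq(n-1-j)\,\mu_j(\zeta).
\]
That is, $\mu_j\big((t\zeta)'\big)\geq0$ for all $\zeta\geq0$. So the distributional derivative of $\mu_j$ is nonpositive.
\end{proof}

\subsection{The initial value}

It remains to relate $p_j$ to $\Omega$. On $\{\psi>0\}$ let $h_j:=\psi^{-j-2}\tau_j$. By the proof of Theorem~\ref{geometry}, $h_j$ is the function $\sigma_j$ of the slice $\Sigma_z$. Set $S_j(z):=\int_{\Sigma_z}h_j$. The coarea formula $\psi\,dA=d\Sigma_z\,dz$ gives
\begin{equation}\label{coarea}
\int\zeta\,S_j\,dz=\int_{\{\psi>0\}}\zeta\,\psi\,h_j,\qquad \int\zeta\,\tau_j=\int_{\{\psi>0\}}\zeta\,\psi^{j+2}h_j .
\end{equation}

\begin{lem}\label{slices}
For $0\leq j<k$ and $0\leq\zeta\in C_c^\infty(0,\infty)$, we have $\int\zeta S_j\,dz=\int\zeta\tau_j+O(1)$ as $\ell\to\infty$.
\end{lem}

\begin{proof}
Since $0\leq1-\psi^{j+1}\leq(j+1)|\nu_z|$, by \eqref{coarea} it is enough to show that
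\begin{equation}\label{tilt}
\int_{\{\psi>0\}}\zeta\,|\nu_z|\,h_j\leq C .
\end{equation}
For $j=0$ we have $h_0=1$, and \eqref{tilt} is contained in Lemma~\ref{bounds}.

Let $j\geq1$, and suppose that the lemma holds for $j-1$ and all $\zeta$. Then $\int|\zeta'|S_{j-1}\,dz\leq C\ell$. For $0<\delta<\frac12$ we apply \eqref{div}, with index $j-1$, to $Y=\zeta\varphi\,e$, where now $\varphi:=\max\{\psi,\delta\}^{-j}$. On $\{\psi>\delta\}$,
\[
T_{j-1}(\nabla\varphi,e^\top)=j\psi^{-j-2}\nu_z\,(\psi^2\sigma_j-\tau_j)=j\nu_z(\varphi\,\sigma_j-h_j).
\]
Therefore
\[
j\int_{\{\psi>\delta\}}\zeta\nu_zh_j+j\delta^{-j}\int_{\{\psi\leq\delta\}}\zeta\nu_z\sigma_j=\ell^{-1}\int\zeta'\varphi\,\tau_{j-1}\leq\ell^{-1}\int|\zeta'|\,S_{j-1}\,dz\leq C .
\]
Since $s>0$, on the support of $\zeta$ we have $\nu_z\geq-a/z\geq-\frac12$ for large $\ell$. So $\nu_z>0$ on $\{\psi\leq\delta\}$, and the second integral is nonnegative. On $\{\nu_z<0\}$ we have $\psi\geq\frac12$ and thus $h_j\leq C\sigma_j$, so this set contributes a bounded amount by Lemma~\ref{bounds}. Letting $\delta\to0$ we obtain \eqref{tilt}.
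\end{proof}

\begin{prop}\label{initial}
For $0\leq j<k$ we have $p_j(t)\geq I_j^*(\Omega)$ for a.e.\ $t\in(0,1)$.
\end{prop}

\begin{proof}
By Theorem~\ref{geometry}, for a.e.\ $t<1$ the set $D_t$ is a competitor in Definition~\ref{def-om}. Hence
\[
S_j(t\ell)=c_jI_j(tD_t)\geq c_j\,t^{n-1-j}I_j^*(\Omega).
\]
By Lemma~\ref{slices} and \eqref{limit}, $p_j(t)\geq t^{n-1-j}I_j^*(\Omega)$ a.e.\ in $(0,1)$. Since $p_j$ is nonincreasing, we conclude by letting $t\uparrow1$.
\end{proof}

\section{Asymptotic Roundness and the Main Inequality}\label{sec_con}

We now use the reflection estimate \eqref{annulus} to compare the different curvature integrals as $t\to0$.

\begin{thm}\label{main}
Inequality \eqref{hull} holds for every bounded open set $\Omega\subset\R^n$ with smooth boundary.
\end{thm}

The outer radius $d_\ell(t):=\sup_{y\in D_t}|y|$ is nonincreasing in $t$ and at most $a/t$. By Helly's theorem we may assume that $d_\ell\to d$ pointwise on $(0,1)$. Set $\bar r(t):=t\,d(t)\leq a$ and $p_k:=\beta$.

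\begin{lem}\label{radius}
For a.e.\ $t\in(0,1)$,
\[
p_0(t)\geq\big(\bar r(t)-3\rho t\big)_+^{\,n-1}\qquad\hbox{and}\qquad p_j(t)\leq\bar r(t)\,p_{j+1}(t)\quad\hbox{for }0\leq j<k .
\]
\end{lem}

\begin{proof}
By \eqref{annulus}, for large $\ell$ the slice $tD_t$ contains the open ball of radius $t(d_\ell(t)-3\rho)_+$. So the area of its boundary is at least that of this ball. Since $dA\geq d\Sigma_z\,dz$, the first inequality follows from Fatou's lemma.

Let $0<t<t'<1$. At heights between $t\ell$ and $t'\ell$ we have $|x|\leq t'd_\ell(t)$ on $M$. We use \eqref{id2} with $\zeta\geq0$ supported in $(t,t')$, together with \eqref{limit} and the relation $(n-1-j)c_j=(j+1)c_{j+1}$. This gives $\mu_j\leq t'd(t)\,\mu_{j+1}$ on $(t,t')$. The second inequality follows at Lebesgue points as $t'\downarrow t$.
\end{proof}

{\bf Proof of Theorem~\ref{main}:}
By Lemma~\ref{radius} and Proposition~\ref{initial}, for a.e.\ $t\in(0,1)$,
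\[
\big(\bar r(t)-3\rho t\big)_+^{\,n-1}\leq\bar r(t)^k\beta\qquad\hbox{and}\qquad I_j^*(\Omega)\leq\bar r(t)^{k-j}\beta .
\]
Choose such values $t_i\to0$ with $\bar r(t_i)\to r_\infty$. The first inequality gives $r_\infty^{\,n-1-k}\leq\beta$. The second then gives
\[
I_j^*(\Omega)\leq\beta^{\frac{k-j}{n-1-k}+1}=\beta^{\frac{n-1-j}{n-1-k}} .
\]
By Proposition~\ref{conserve}, $\beta\leq I_k^+(\Omega)+C_0\e$. It remains to let $\e\to0$.
\hfill$\Box$

\section{Exhaustible Sets}\label{sec_exh}

Our aim here is to show that exhaustible sets are outward minimizing, and that this class is stable under passing to sublevel sets.

We use a regularized maximum $\max_\eta$. This is a smooth convex function on $\R^2$, nondecreasing in each variable, such that $\max_\eta(u+c,v+c)=\max_\eta(u,v)+c$ and $\max\leq\max_\eta\leq\max+\eta$, and which equals $\max(u,v)$ when $|u-v|\geq\eta$. The Hessian of $\max_\eta(u,v)$ is a convex combination of $D^2u$ and $D^2v$ plus a nonnegative matrix. So it lies in $\Gamma_i$ if $D^2u$ and $D^2v$ do. We will also use the identity
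\begin{equation}\label{rankone}
\sigma_i(S+K\,\xi\otimes\xi)=\sigma_i(S)+K\sigma_{i-1}(S_\xi),\qquad|\xi|=1 .
\end{equation}
It shows that $S+K\xi\otimes\xi\in\Gamma_i$ for large $K$ whenever $S_\xi\in\Gamma_{i-1}$. Conversely, if $D^2w\in\Gamma_i$, then the regular level sets of $w$ are strictly $(i-1)$-convex.

\begin{lem}\label{level}
Let $w$ be smooth with $D^2w\in\Gamma_{j+2}$, and let $t_1<t_2$ be regular values such that $\{t_1\leq w\leq t_2\}$ is compact. Then $\int_{\{w=t_1\}}\sigma_j\leq\int_{\{w=t_2\}}\sigma_j$.
\end{lem}

\begin{proof}
Consider the graph of $Kw$, with the downward normal, and let $W:=(1+K^2|Dw|^2)^{1/2}$. Choose a unit vector $\xi$ parallel to $Dw$, and let $S:=D^2w$. The shape operator of the graph is similar to $(K/W)PSP$, where $P$ is the identity on $\xi^\perp$ and $P\xi=\xi/W$. Expanding in principal minors,
\[
\sigma_{j+1}(PSP)=(1-W^{-2})\,\sigma_{j+1}(S_\xi)+W^{-2}\sigma_{j+1}(S)>0 .
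\]
Hence $\operatorname{div}(T_je^\top)=-(j+1)\sigma_{j+1}\nu_z\geq0$ on the graph. The flux of $T_je^\top$ through the slice over $\{w=t_i\}$ is $\int_{\{w=t_i\}}\psi^{j+1}\sigma_j$, where $\psi=K|Dw|/W$. We apply the divergence theorem and let $K\to\infty$.
\end{proof}

\begin{prop}\label{exhaust}
An $m$-exhaustible set is outward minimizing of order $j$ for all $j\leq m-2$.
\end{prop}

\begin{proof}
Let $\Omega=\{w<0\}$ be as in Definition~\ref{def-ex}, and let $D\supset\overline\Omega$ be strictly $(j+1)$-convex. Let $d$ be the signed distance to $\partial D$, negative in $D$. By \eqref{rankone}, for large $K_1$ the function $v:=e^{K_1d}-1$ has its Hessian in $\Gamma_{j+2}$ on a collar $\{|d|\leq\delta\}$ disjoint from $\overline\Omega$.

Let $t_2:=\max_{\overline D}w+3$, and choose $K$ so large that $t_2+Kv<-1$ on $\{d=-\delta\}$. On $\overline D$ define $\tilde w:=\max_1(w,t_2+Kv)$ in the collar and $\tilde w:=w$ elsewhere. Then $\tilde w$ is smooth and $D^2\tilde w\in\Gamma_{j+2}$. It equals $w$ near $\overline\Omega$ and $t_2+Kv$ near $\partial D$, and $0<\tilde w<t_2$ on $D\setminus\overline\Omega$. Lemma~\ref{level} gives $I_j(\Omega)\leq I_j(D)$.
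\end{proof}

\begin{lem}\label{examples}
\begin{itemize}
\item[(a)] A star-shaped, strictly $(m-1)$-convex set is $m$-exhaustible.
\item[(b)] Let $\Omega$ be $m$-exhaustible, and let $u\in C^\infty(\Omega)\cap C(\overline\Omega)$ satisfy $D^2u\in\Gamma_m$ in $\Omega$ and $u=0$ on $\partial\Omega$. Then $\{u<t\}$ is $m$-exhaustible for every regular value $t\in(\min u,0)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Assume that $x_0=0$, and let $f$ be the $1$-homogeneous function that equals $1$ on $\partial\Omega$. By \eqref{rankone} and homogeneity, $D^2(f^K)\in\Gamma_m$ away from the origin for some $K\geq2$. For small $\delta>0$, the function $w:=\max_\delta\big(f^K,\delta(2+|x|^2)\big)-1$ has the required properties.

(b) Let $\Omega=\{w<0\}$, and choose $\delta>0$ such that $w\leq-2\delta$ on $\{u\leq t/2\}$. For large $K$, the function $\max_1\big(u,K(w+\delta)\big)$ equals $u$ on $\{u\leq t/2\}$ and equals $K(w+\delta)$ near $\partial\Omega$. We extend it by $K(w+\delta)$ outside $\Omega$ and subtract $t$.
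\end{proof}

\begin{thm}\label{equality}
If $\Omega$ is $(k+1)$-exhaustible and $0\leq j<k\leq n-2$, then $R_k(\Omega)\geq R_j(\Omega)$, with equality only if $\Omega$ is a ball.
\end{thm}

\begin{proof}
The inequality follows from Theorem~\ref{main} and Proposition~\ref{exhaust}. Suppose that equality holds. For $\phi\in C_c^\infty(\R^n)$ and small $|\delta|$, the set $\{w+\delta\phi<0\}$ is still $(k+1)$-exhaustible. So $\Omega$ is a critical point of $\log R_k-\log R_j$. Under a normal velocity $V$, the variation of $\int\sigma_i$ is $(i+1)\int\sigma_{i+1}V$. We obtain
\[
E_{k+1}=c\,E_{j+1}>0\ \hbox{ on }\partial\Omega,\qquad c:=I_k(\Omega)/I_j(\Omega).
\]
Thus $\kappa\in\Gamma_{k+1}$, and $E_k/E_j\geq E_{k+1}/E_{j+1}=c$, with equality only at umbilic points. But $\int(E_k-cE_j)=0$ by the definition of $c$. So $\partial\Omega$ is umbilic, and $\Omega$ is a disjoint union of equal balls. For such a union $R_k=R_j$ holds only if there is one ball.
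\end{proof}

\section{Symmetrization for Hessian Operators}\label{sec_sym}

In this section $2\leq m\leq n-1$, $k=m-1$, $\Omega$ is $m$-exhaustible and $R_\Omega:=R_{m-2}(\Omega)$. A function $u$ is called \emph{admissible} if $u\in C^\infty(\Omega)\cap C(\overline\Omega)$, $D^2u\in\Gamma_m$ in $\Omega$, and $u=0$ on $\partial\Omega$.

Let $\mathcal T\subset(\min u,0)$ be the set of regular values of $u$. It is open and has full measure. For $t\in\mathcal T$ set $\Omega_t:=\{u<t\}$ and $R(t):=R_{m-2}(\Omega_t)$. Following Tso \cite{Tso}, we define the symmetrization of $u$ on $B_{R_\Omega}$ by
\[
u^\sharp(x):=U(|x|),\qquad U(r):=\inf\{t\in\mathcal T:\ R(t)>r\},\qquad\inf\emptyset:=0 .
\]
For a smooth radial function $v$ with $v'\geq0$ we have $\int_{B_r}\sigma_m(D^2v)=\frac{c_k}m\,r^{n-m}v'(r)^m$.

We recall a theorem of Wang \cite{Wa1}. On a bounded, connected, smooth and strictly $(m-1)$-convex domain there is a unique $\lambda_m>0$ for which $\sigma_m(D^2u)=\lambda_m|u|^m$ has an admissible solution $u\in C^{1,1}(\overline\Omega)$. This solution is unique up to a positive factor. In particular it is radial on a ball.

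\begin{thm}\label{symm}
Let $u$ be admissible.
\begin{itemize}
\item[(a)] $U$ is absolutely continuous, $\|u\|_{L^q(\Omega)}\leq\|u^\sharp\|_{L^q(B_{R_\Omega})}$ for all $q\geq1$, and
\[
\int_\Omega(-u)\,\sigma_m(D^2u)\,dx\geq\frac{c_k}m\int_0^{R_\Omega}U'(r)^{m+1}r^{n-m}\,dr .
\]
If both sides are finite and equal, then $\Omega$ is a ball.
\item[(b)] Suppose that $f:=\sigma_m(D^2u)$ is bounded, and let $f^*$ be the Schwarz symmetrization of $f\chi_\Omega$. Let $v$ be the radial solution of $\sigma_m(D^2v)=f^*$ in $B_{R_\Omega}$ with $v'\geq0$ and $v(R_\Omega)=0$. Then $v\leq u^\sharp\leq0$.
\item[(c)] If $\Omega$ is connected, then $\lambda_m(\Omega)\geq\lambda_m(B_{R_\Omega})$, with equality only if $\Omega$ is a ball.
\end{itemize}
\end{thm}

The proof follows the classical scheme of \cite{Tso,Tr2}. The new ingredient is the next lemma, for level sets that need not be convex.

\begin{lem}\label{key}
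$R$ is increasing on $\mathcal T$, with $R'>0$ and $R\leq R_\Omega$. For $t\in\mathcal T$ we have $|\Omega_t|\leq|B_{R(t)}|$ and
\begin{equation}\label{star}
\int_{\Omega_t}\sigma_m(D^2u)\,dx\geq\frac{c_k}m\,\frac{R(t)^{n-m}}{R'(t)^m}.
\end{equation}
Equality in \eqref{star} holds only if $\Omega_t$ is a ball.
\end{lem}

\begin{proof}
By Lemma~\ref{examples}(b), $\Omega_t$ is $m$-exhaustible. Proposition~\ref{exhaust} then shows that $R$ is nondecreasing and that $R\leq R_\Omega$. We have $R(t)\geq R_0(\Omega_t)$, trivially if $m=2$ and by Theorem~\ref{equality} if $m>2$. So the volume bound follows from the isoperimetric inequality.

Write $\langle\phi\rangle:=c_k^{-1}\int_{\partial\Omega_t}\sigma_k\phi$. The divergence theorem and the first variation formula give
\[
\int_{\Omega_t}\sigma_m(D^2u)\,dx=\frac{c_k}m\langle|Du|^m\rangle,\qquad R^{n-m}R'=\langle|Du|^{-1}\rangle>0 .
\]
By Theorem~\ref{equality}, $\langle1\rangle=I_k(\Omega_t)\geq R^{n-m}$, with equality only for a ball. Now \eqref{star} follows from H\"older's inequality $\langle1\rangle^{m+1}\leq\langle|Du|^m\rangle\langle|Du|^{-1}\rangle^m$.
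\end{proof}

{\bf Proof of Theorem~\ref{symm}:}
(a) For $t\in\mathcal T$ we have $U(R(t))=t$ and $\{u^\sharp<t\}=B_{R(t)}$. So the comparison of the $L^q$ norms follows from $|\Omega_t|\leq|B_{R(t)}|$.

The measure $dU$ has total mass at most $|\min u|$. On the open set $R(\mathcal T)$, where $U$ is smooth, it already has mass $|\mathcal T|=|\min u|$. Hence $U$ is absolutely continuous, and $U'=0$ a.e.\ outside $R(\mathcal T)$. By \eqref{star},
\[
\int_\Omega(-u)\,\sigma_m(D^2u)\,dx=\int_{\mathcal T}\int_{\Omega_t}\sigma_m(D^2u)\,dx\,dt\geq\frac{c_k}m\int_{\mathcal T}\frac{R^{n-m}}{(R')^m}\,dt=\frac{c_k}m\int_0^{R_\Omega}(U')^{m+1}r^{n-m}\,dr .
\]
If both sides are finite and equal, then $\Omega_t$ is a ball for a.e.\ $t$. In that case $\Omega$ is an increasing union of balls, and thus a ball.

\medskip

(b) By the volume bound and the Hardy--Littlewood inequality,
\[
\int_{\Omega_t}f\leq\int_{B_{R(t)}}f^*=\frac{c_k}m\,R(t)^{n-m}\,v'(R(t))^m .
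\]
Together with \eqref{star}, this gives $\frac d{dt}v(R(t))\geq1$ on $\mathcal T$. Since $v\circ R$ is nondecreasing and nonpositive, integration from $t$ to $0$ yields $v(R(t))\leq t$. Hence $v(r)\leq t$ whenever $r<R(t)$, that is, $v\leq u^\sharp$.

\medskip

(c) Let $u$ be the eigenfunction of $\Omega$, and let $\phi(r)<0$ be the eigenfunction of $B_{R_\Omega}$. Then
\[
(r^{n-m}\phi'^{\,m})'=\bar\lambda\,r^{n-1}|\phi|^m,\qquad\bar\lambda:=\frac m{c_k}|\Sp^{n-1}|\,\lambda_m(B_{R_\Omega}).
\]
Let $U_\delta:=\min\{U+\delta,0\}$ and $Z:=|U_\delta|\phi'/|\phi|$. The function $r^{n-m}Z^m|U_\delta|$ vanishes at $r=0$ and near $r=R_\Omega$. Integrating its derivative and using Young's inequality, we find
\[
\bar\lambda\int_0^{R_\Omega}|U_\delta|^{m+1}r^{n-1}dr=\int_0^{R_\Omega}\big[(m+1)Z^mU_\delta'-mZ^{m+1}\big]r^{n-m}dr\leq\int_0^{R_\Omega}(U')^{m+1}r^{n-m}dr .
\]
Let $\delta\to0$. By (a),
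\[
\lambda_m(\Omega)\int_\Omega|u|^{m+1}=\int_\Omega(-u)\,\sigma_m(D^2u)\geq\lambda_m(B_{R_\Omega})\int_{B_{R_\Omega}}|u^\sharp|^{m+1}\geq\lambda_m(B_{R_\Omega})\int_\Omega|u|^{m+1}.
\]
Equality of the eigenvalues forces equality in (a), so that $\Omega$ is a ball.
\hfill$\Box$

\appendix

\section{Regularity}\label{app_reg}

Here we prove Theorem~\ref{exist}, by the method of \cite{CNS}. In this appendix constants may depend on $\min G$ and $\|G\|_{C^2}$.

The function $F$ in \eqref{eqF} is homogeneous of degree one in $(A,\gamma)$. It is also jointly concave on $\Gamma_m\times(0,\infty)$. Indeed $\sigma_m/\sigma_k$ and $\sigma_k^{1/k}$ are concave, while $(\gamma,y)\mapsto\gamma^{k+1}/y^k$ is convex and decreasing in $y$. On a solution we have $\sigma_m\geq\gamma^m$, and thus $\sigma_k\geq c\gamma^k$ by Maclaurin's inequality. Consequently, with $A=(h_{ij})$,
\begin{equation}\label{Fg}
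-C\leq F_\gamma<0,\qquad \frac bs\leq F^{ij}h_{ij}=\frac bs-\gamma F_\gamma\leq\frac bs+C\gamma .
\end{equation}

\noindent{\bf 1. The radius.} Let $u:=\log\varrho$, $W:=(1+|\nabla u|^2)^{1/2}$ and $P:=(\mathrm{Id}+\nabla u\otimes\nabla u)^{-1/2}$, where derivatives are taken on $\Sp^n$. Then $s=r/W$, and \eqref{eqF} becomes
\begin{equation}\label{equ}
F\Big(W^{-1}(\mathrm{Id}-P\,\nabla^2u\,P),\ G^{1/m}e^{-\frac{n+1-m}mu}\Big)=b\,W .
\end{equation}
Let $\bar G:=\binom nm-b\binom nk=\frac1m\binom nk$. At a maximum of $u$ the first argument is at least $\mathrm{Id}$, and at a minimum it is at most $\mathrm{Id}$. Hence
\[
\min G\leq\bar G\,\varrho^{\,n+1-m}\leq\max G .
\]
In particular $\gamma$ is bounded away from zero, and $\gamma$ and its first two derivatives in $\R^{n+1}$ are bounded on $M$.

\medskip

\noindent{\bf 2. The gradient.} From now on $\nabla$ is the connection of $M$, and $X_p:=X\cdot e_p$. We have
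\[
\nabla_{ij}s=X_p\nabla_ph_{ij}+h_{ij}-s\,(h^2)_{ij},\qquad\nabla_{ij}\tfrac{r^2}2=\delta_{ij}-s\,h_{ij}.
\]
Let $\cL:=F^{ij}\nabla_{ij}+bs^{-2}X_p\nabla_p$. Differentiating \eqref{eqF} once and using \eqref{Fg}, we get
\begin{equation}\label{Ls}
\cL s=\frac bs-s\,F^{ij}(h^2)_{ij}+O(1),\qquad \cL\frac{r^2}2\geq\frac{b\,r^2}{s^2}-C .
\end{equation}
Let $K:=2/\min\varrho^2$. At a minimum point of $\log s-Kr^2/2$,
\[
0\leq\frac{\cL s}s-K\cL\frac{r^2}2\leq-\frac b{s^2}+\frac Cs+C .
\]
So $s\geq c>0$ at this point, and hence everywhere on $M$.

\medskip

\noindent{\bf 3. The curvature.} Consider a point at which $\kappa_1/s$ is maximal, where $\kappa_1$ is the largest principal curvature. Choose normal coordinates in which $A$ is diagonal at this point and $h_{11}=\kappa_1$. Differentiating \eqref{eqF} twice and using the joint concavity of $F$,
\[
F^{ij}\nabla_{11}h_{ij}\geq\nabla_{11}(b/s)-F_\gamma\nabla_{11}\gamma\geq-bs^{-2}X_p\nabla_ph_{11}+\frac bs\,\kappa_1^2-C(1+\kappa_1).
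\]
By the commutation formula $\nabla_{ii}h_{11}=\nabla_{11}h_{ii}+\kappa_i\kappa_1^2-\kappa_i^2\kappa_1$ and \eqref{Fg}, it follows that
\[
\cL h_{11}\geq\frac{2b}s\,\kappa_1^2-\kappa_1F^{ij}(h^2)_{ij}-C(1+\kappa_1).
\]
At the maximum point we have $s\,\cL h_{11}-\kappa_1\cL s\leq0$. By \eqref{Ls} this gives $2b\kappa_1^2\leq C(1+\kappa_1)$. So $\kappa_1\leq C$ on $M$, and $|A|\leq C$ because $\sigma_1>0$.

\medskip

\noindent{\bf 4. Conclusion.} Since $\sigma_m\geq\gamma^m\geq c$, the matrix $A$ stays in a compact subset of $\Gamma_m$. Thus \eqref{equ} is uniformly elliptic and concave in $\nabla^2u$. The Evans--Krylov and Schauder estimates \cite[Chapter 17]{GT} then bound all derivatives of $u$.

These bounds are uniform along the path $G_\tau:=(1-\tau)\bar G+\tau G$, $0\leq\tau\leq1$. At $\tau=0$ the unit sphere is a solution. The linearization of \eqref{equ} has the form $-a^{ij}\nabla_{ij}+b^i\nabla_i+c(\omega)$ with $(a^{ij})>0$, and $c(\omega)>0$ because $F_\gamma<0$. It is therefore invertible, and the continuity method gives a solution at $\tau=1$.
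\hfill$\Box$

\section{An algebraic inequality}

Newton's inequality in $n$ variables is not sharp on cylinders. The following version is, and its correction term is the one that can be integrated by parts in Proposition~\ref{monotone}.

\begin{lem}\label{newton}
Let $0\leq j\leq m-2$ and $\alpha:=\frac{n(n-1-j)}{(n-m)(n-m+1)}-(j+1)$. For every $n\times n$ matrix $A\in\Gamma_m$ and every unit vector $\xi$,
\[
(j+1)\sigma_{j+1}+\alpha\big(\sigma_{j+1}-T_{j+1}(\xi,\xi)\big)\geq\frac{n-1-j}b\,\frac{\sigma_m}{\sigma_{m-1}}\,T_j(\xi,\xi).
\]
\end{lem}

\begin{proof}
The Newton tensors are diagonal in an eigenbasis of $A$, and both sides are affine in $\xi\otimes\xi$. So we may assume that $\xi$ is an eigenvector, with eigenvalue $x$. Let $s_i:=\sigma_i(A_\xi)=T_i(\xi,\xi)$. Then $\sigma_i=s_i+xs_{i-1}$ and $s_0,\dots,s_{m-1}>0$. Set $y:=s_{m-1}/s_{m-2}$, and note that $y+x>0$.

Newton's inequality in $n-1$ variables gives $s_m\leq c\,y^2s_{m-2}$, where $c:=\frac{(m-1)(n-m)}{m(n-m+1)}<1$. Using $y^2/(y+x)\geq y-x$, we get
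\[
\frac{\sigma_m}{\sigma_{m-1}}\leq\frac{cy^2+xy}{y+x}=y-(1-c)\frac{y^2}{y+x}\leq cy+(1-c)x .
\]
Since $A_\xi\in\Gamma_{m-1}$, its normalized quotients $E_i/E_{i-1}$ are nonincreasing for $i\leq m-1$. Hence
\[
cy=b\,\frac{m-1}{n-m+1}\,\frac{s_{m-1}}{s_{m-2}}\leq b\,\frac{j+1}{n-1-j}\,\frac{s_{j+1}}{s_j}.
\]
We multiply by $(n-1-j)s_j/b$ and use $(1-c)/b=\frac n{(n-m)(n-m+1)}$ to obtain
\[
\frac{n-1-j}b\,\frac{\sigma_m}{\sigma_{m-1}}\,s_j\leq(j+1)s_{j+1}+(\alpha+j+1)\,xs_j .
\]
This is the claim, because $xs_j=\sigma_{j+1}-s_{j+1}$.
\end{proof}

\end{document}
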